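# Minimax Confidence Intervals for the Wasserstein Distance in General Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct confidence intervals for the Wasserstein cost $W_r^r(P,Q)$, for every $r\ge1$ and $d\ge 2$, which have finite-sample coverage for all distributions on $[0,1]^d$ and whose length adapts to smoothness. For $r\ge2$, at positive densities of Hölder smoothness $s>2$, their expected length is $O(n^{-1/2}+n^{-4/d})$, whereas the empirical cost has error of order $n^{-2/d}$ when $d\ge5$. No interval with the same coverage guarantee improves on this order at any such pair with $P\ne Q$. Dimension eight is critical: an assumption-free interval can match the asymptotic length of the efficient Wald interval if and only if $d\le7$. For $1<r<2$ and sufficiently smooth densities, the minimax length is $n^{-1/2}+n^{-2r/d}$. The main tool is a stability inequality for the transport cost which requires no regularity of optimal maps, and whose right-hand side can be bounded from data.

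## 1 Introduction

The Wasserstein distance compares two distributions through the least cost of rearranging one into the other. For $r\ge 1$ and distributions $P,Q$ on $\Omega=[0,1]^d$, it is the $r$-th root of
$$
T(P,Q)=W_r^r(P,Q)=\min_{\pi\in\Pi(P,Q)}\int|x-y|^r\,d\pi(x,y),
$$
where $\Pi(P,Q)$ is the set of couplings of $P$ and $Q$.

Manole, Balakrishnan and Wasserman (2022) showed that the trimmed one-dimensional and Sliced Wasserstein distances admit confidence intervals with two properties. Their coverage requires essentially no assumptions, and their length shrinks to the optimal order when the distributions happen to be regular. That construction rests on quantile functions, and its authors left inference for the Wasserstein distance in higher dimension as an open problem.

We address this problem. Given independent i.i.d. samples $X_1,\dots,X_n\sim P$ and $Y_1,\dots,Y_n\sim Q$, call an interval $C_n$ *honest* if
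$$
\inf_{P,Q\in\mathcal P(\Omega)}\mathbb P\big(T(P,Q)\in C_n\big)\ge1-\alpha, \tag{1}
$$
where $\mathcal P(\Omega)$ contains all Borel distributions on $\Omega$. Taking $r$-th roots gives an interval for $W_r(P,Q)$.

Take $r=2$ and $d\ge5$ for illustration. In the worst case, $T(P,Q)$ cannot be estimated faster than $n^{-2/d}$, up to logarithms. Smoothness permits the rate $n^{-1/2}$, but smoothness cannot be confirmed from data, so it is unclear whether an honest interval can profit from it at all. We show that it can, and we determine by how much. For $r\ge2$, and any two distinct positive densities of smoothness $s>2$, the answer is as follows.

| | $d\le7$ | $d=8$ | $d\ge9$ |
|---|---|---|---|
| Order of the shortest honest length | $n^{-1/2}$ | $n^{-1/2}$ | $n^{-4/d}$ |
| Efficient Wald length attainable | yes | no | no |

The term $n^{-4/d}$ is the bias that the empirical cost would have with $n^2$ observations.

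**Our Contributions.**

- We bound the error of linearizing $T$ at a pilot pair by Hellinger distances on anisotropic partitions (Theorem 1). The bound holds for all $P,Q$, and allows the optimal maps to be discontinuous.
- We construct an honest interval whose length adapts to unknown smoothness (Theorem 2).
- We prove lower bounds which match this length, without logarithmic factors, once the densities are smooth enough (Theorem 3 and Corollary 2).
- We show that for $r\ge 2$, honesty and asymptotic efficiency are compatible exactly when $d\le7$ (Theorem 4).

**Notation.** Throughout, $d\ge2$, $\alpha\in(0,1/2)$, $B=d^{r/2}$ and
$$\rho=r\wedge2.$$
We write $Pf=\int f\,dP$, $\lambda$ for Lebesgue measure, and $z_\alpha$ for the $(1-\alpha/2)$-quantile of $N(0,1)$. The Hellinger distance is given by $H^2(\mu,\nu)=\int(\sqrt{d\mu}-\sqrt{d\nu})^2$. The class $\mathcal D(M)$ contains the distributions on $\Omega$ with density between $1/M$ and $M$. The class $\mathcal H(s,M)\subseteq\mathcal D(M)$ contains those whose density also has $C^s(\Omega)$ norm at most $M$. Constants hidden by $\lesssim$ and $\asymp$ depend on $d$ and $r$, and on other parameters only where stated.

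## 2 Background and Related Work

### 2.1 Kantorovich Duality

We recall some standard facts (Santambrogio, 2015, Chapter 1). The cost $T(P,Q)$ is the maximum of $Pf+Qg$ over pairs satisfying $f(x)+g(y)\le|x-y|^r$ on $\Omega^2$. By *potentials* for $(P,Q)$ we mean a maximizing pair with $f(0)=0$ and
$$f(x)=\min_{y\in\Omega}\{|x-y|^r-g(y)\},\qquad g(y)=\min_{x\in\Omega}\{|x-y|^r-f(x)\}.$$
Potentials exist, are uniformly Lipschitz, and have oscillation at most $B$. Their *slack* $D(x,y)=|x-y|^r-f(x)-g(y)$ lies in $[0,2B]$, and vanishes on the support of every optimal coupling. For all $P',Q'\in\mathcal P(\Omega)$,
$$
T(P',Q')=P'f+Q'g+\min_{\pi\in\Pi(P',Q')}\int D\,d\pi. \tag{2}
$$

Suppose $r>1$ and $P,Q\in\mathcal D(M)$. Differentiating $D(\cdot,y)$ at a minimum shows that, under any optimal coupling,
$$
\nabla f(x)=r|x-y|^{r-2}(x-y)\quad\text{almost surely}. \tag{3}
$$
The potentials are therefore unique. By the Arzelà–Ascoli theorem, potentials of pairs converging weakly to $(P,Q)$ converge uniformly to $(f,g)$.

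We write $\sigma^2=\operatorname{Var}_Pf+\operatorname{Var}_Qg$. For any $r\ge1$ and distinct $P,Q\in\mathcal D(M)$ we have $\sigma>0$, because constant potentials would give $T(P,Q)\le0$.

### 2.2 Related Work

For $d\ge5$, the empirical cost has risk $O(n^{-\rho/d})$ (Chizat et al., 2020; Manole and Niles-Weed, 2024). This rate is minimax up to logarithms; see also Niles-Weed and Rigollet (2022) and Kato and Wang (2026). Markov's inequality turns it into an honest interval whose length is of order $n^{-\rho/d}$ at every pair.

Central limit theorems for the empirical cost in general dimension are centered at its expectation (del Barrio and Loubes, 2019). Centering at $T(P,Q)$ is possible in discrete and low-dimensional settings; see the survey of del Barrio et al. (2025).

The closest result to ours is that of Manole, Balakrishnan, Niles-Weed and Wasserman (2024). For $r=2$ and $s>d/2-2$, they obtain efficient estimators and asymptotic intervals, on the torus or under regularity conditions on the optimal map. Those intervals rely on smoothness for their coverage. The underlying stability bounds, sharpened by Balakrishnan and Manole (2025), require a bi-Lipschitz optimal map. Delalande and Mérigot (2023) prove stability of potentials without this requirement, for $r=2$ and a fixed regular source.

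The scale $n^{-2/d}$ is known from goodness-of-fit testing in Wasserstein distance (Deng, Li and Wu, 2017; Lee, Kim and Park, 2026), which builds on the multiscale tests of Do Ba et al. (2011). Those tests compare $P$ with one known distribution, and correspond here to zero potentials. We borrow their multiscale strategy, and we allocate error unevenly across scales, as Lee, Kim and Park also do.

Our lower bounds use the sample–resample argument of distribution-free inference (Barber, 2020; Lee and Barber, 2021). Bounding the optimality gap of a candidate solution with fresh data is classical in stochastic programming (Mak, Morton and Wood, 1999). We know of no earlier interval satisfying (1) for $d\ge2$ which is proved to adapt to smoothness.

## 3 Linearizing the Wasserstein Cost

Fix a *pilot* pair $(\hat P,\hat Q)$, both with support $\Omega$, and potentials $(\hat f,\hat g)$ for it. By (2), $T(P,Q)$ is the sum of a linear term $P\hat f+Q\hat g$, which is easy to estimate, and a nonnegative remainder. This section bounds the remainder by quantities that data can control.

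A *partition of unity* is a finite family $\mathcal X$ of nonzero functions $\zeta\ge0$ on $\Omega$ which sum to one and have Lipschitz square roots. Define
$$
H^2_{\mathcal X}(P,\hat P)=\sum_{\zeta\in\mathcal X}\Big(\sqrt{P\zeta}-\sqrt{\hat P\zeta}\Big)^2,\qquad I(\mathcal X)=\int_\Omega\sum_{\zeta\in\mathcal X}|\nabla\sqrt\zeta|^2 .
$$
Let $\kappa\in[1,\infty]$ be the larger of the ratios of supremum to infimum of the two pilot densities, with $\kappa=\infty$ if a density does not exist. Set $\omega(t)=(\sqrt\kappa\,t)\wedge t^{1/\rho}$, read as $t^{1/\rho}$ when $\kappa=\infty$.

**Theorem 1.** *Let $J\ge0$ be an integer, and let $\tau_j=2^{j-J}$. There exist partitions of unity $\mathcal X_j,\mathcal Y_j$, $0\le j\le J$, depending only on $(\hat f,\hat g)$ and $J$, with*
$$
|\mathcal X_j|\vee|\mathcal Y_j|\lesssim\tau_j^{-d},\qquad I(\mathcal X_j)\vee I(\mathcal Y_j)\lesssim\tau_j^{-2}, \tag{4}
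$$
*such that for all $P,Q\in\mathcal P(\Omega)$,*
$$
0\le T(P,Q)-P\hat f-Q\hat g\le K\Big\{\tau_0+\sum_{j=0}^J(j+1)\tau_j\Big[\omega\big(H_{\mathcal X_j}(P,\hat P)\big)+\omega\big(H_{\mathcal Y_j}(Q,\hat Q)\big)\Big]\Big\}^\rho. \tag{5}
$$
*The constant $K$ depends only on $d$ and $r$.*

Inequality (5) resembles the dyadic bounds on $W_r^r(P,\hat P)$ of Weed and Bach (2019), with two differences. It holds around an arbitrary pilot pair, and for $r\ge2$ and finite $\kappa$ it is quadratic in the discrepancies.

The difficulty is that $\hat f$ may have kinks, across which a displacement of size $\tau$ costs $\tau$ rather than $\tau^2$. Our cells are thin across the kinks and long along them. Bound (4) says that they are no more numerous, and on average no rougher, than cubes of side $\tau_j$. The proof is in Appendix B.

We measure the accuracy of a pilot by
$$
\eta(P,\hat P)=\sup\Big\{Pu-\hat Pu:\ u\text{ Lipschitz},\ \int_\Omega|\nabla u|\le1\Big\}.
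$$

**Corollary 1.** *If $\kappa<\infty$ and $\eta(P,\hat P)\vee\eta(Q,\hat Q)\le\eta$ for some $\eta\in(0,1/2]$, then*
$$0\le T(P,Q)-P\hat f-Q\hat g\lesssim\big(\sqrt\kappa\,\eta\log^2(1/\eta)\big)^\rho.$$

## 4 Finite-Sample Confidence Intervals

### 4.1 Construction

Let $n\ge8$, and fix $\beta\in(0,\alpha/5]$. We use the last $n_1=\lfloor n/\log n\rfloor$ observations of each sample for the pilot, and the first $m=n-n_1$ for inference.

**The pilot.** Fix any $\bar s>2$. We use hard thresholding (Donoho et al., 1996) in a boundary-corrected wavelet basis of $L^2(\Omega)$ with regularity greater than $\bar s$ (Cohen, Daubechies and Vial, 1993). Let $t_n=n^{-1/2}\log^2n$. Keep all empirical scaling coefficients. At levels $j$ with $2^{jd}\le n_1$, keep the empirical wavelet coefficients which exceed $2t_n$ in absolute value. The resulting function integrates to one. It is the density of $\hat P$ if it is strictly positive, and otherwise $\hat P$ is uniform. Define $\hat Q$ likewise.

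Before doing this, we round the pilot observations to a grid so fine that none of these coefficients changes by more than $t_n/2$. The pilot then takes finitely many values, so all subsequent choices are measurable.

**The linear term.** Let $\bar Z$ and $\hat\sigma^2$ be the sample mean and unbiased sample variance of $Z_i=\hat f(X_i)+\hat g(Y_i)$, $i\le m$. Set
$$
w=\frac{z_{\alpha-4\beta}}{\sqrt m}\Big(\hat\sigma+2B\sqrt{\frac{2\log(1/\beta)}{m-1}}\Big)+\frac{2B}{\beta^{3/2}m}.
$$
This half-width is valid in finite samples and asymptotically sharp as $\beta\to0$ slowly, in the spirit of Romano and Wolf (2000).

**The remainder.** For a partition of unity $\mathcal X$ of size $N$, and $b\in(0,1)$, put $q_*=1/(m\sqrt N)$ and
$$
U=\frac1{m(m-1)}\sum_{i\ne i'\le m}\ \sum_{\zeta\in\mathcal X}\frac{(\zeta(X_i)-\hat P\zeta)(\zeta(X_{i'})-\hat P\zeta)}{\hat P\zeta\vee q_*},
$$
$$
\bar H^2(\mathcal X,b)=2(U\vee0)+\Big(\frac{56^2}{b^2}+1\Big)\frac{\sqrt N}m .
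$$
The next lemma is a confidence-bound version of the $\chi^2$-versus-Hellinger test of Daskalakis, Kamath and Wright (2018).

**Lemma 1.** *For every $P\in\mathcal P(\Omega)$, conditionally on the pilot, $H_{\mathcal X}(P,\hat P)\le\bar H(\mathcal X,b)$ with probability at least $1-b$. Moreover,*
$$\mathbb E\,\bar H^2(\mathcal X,b)\lesssim\sum_{\zeta\in\mathcal X}\frac{(P\zeta-\hat P\zeta)^2}{\hat P\zeta}+\frac{\sqrt N}{b^2m}.$$

The bound remains informative until $N$ is of order $n^2$. We therefore apply Theorem 1 with $J=\lceil(2/d)\log_2n\rceil$, so that $\tau_0\asymp n^{-2/d}$. Let $\beta_j=\beta/(2(j+1)^2)$. Let $\hat R$ be the right-hand side of (5), with each $H_{\mathcal X_j}(P,\hat P)$ replaced by $\bar H(\mathcal X_j,\beta_j)$, and likewise for the second sample. Our interval is
$$
C_n^\star=\big[\bar Z-w,\ \bar Z+w+\hat R\big]\cap[0,B].
$$

### 4.2 Bounds on the Confidence Interval Length

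Define
$$
\varepsilon_n=n^{-2/d}+n^{-\frac{s+1}{2s+d}}\log^5n .
$$

**Theorem 2.** *Let $r\ge1$.*

*(i) (Coverage) $C_n^\star$ is honest for every $n\ge8$.*

*(ii) (Length) For all $s\in(0,\bar s]$, $M\ge1$ and $P,Q\in\mathcal H(s,M)$,*
$$
\mathbb E\,\lambda(C_n^\star)\lesssim\frac{T(P,Q)^{1-1/\rho}}{\sqrt n}+\varepsilon_n^\rho ,
$$
*where $0^0=1$, and the constant also depends on $s,M,\alpha,\beta$ and the wavelet basis.*

The interval uses neither $s$ nor $M$, and needs no knowledge of whether $P=Q$. For $d\ge5$ one may intersect it with the empirical interval of Section 2.2, splitting the level between the two. The intersection satisfies Theorem 2 and also has length $O(n^{-\rho/d})$ at every pair.

Coverage does not depend on how the pilot was fitted, so any working model may replace the wavelet estimator. In high dimension, the length can then be bounded without lower bounds on the densities.

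**Proposition 1.** *Let $d>4\rho$. For any fixed pilot with full support, $C_n^\star$ is honest, and for all $P,Q\in\mathcal P(\Omega)$,*
$$
\mathbb E\,\lambda(C_n^\star)\lesssim_{\alpha,\beta} n^{-2\rho/d}+(\log n)^\rho\big\{\chi^2(P,\hat P)+\chi^2(Q,\hat Q)\big\}^{1/2}.
$$

In particular, take $\hat P=(1-\frac1n)P+\frac1n\lambda|_\Omega$, and likewise for $\hat Q$. This shows that when $d>4\rho$, every pair $(P,Q)$ admits an honest interval of expected length $O(n^{-2\rho/d})$ at that pair.

### 4.3 Lower Bounds

The following bounds hold at individual pairs, so they apply even to intervals tailored to one pair.

**Theorem 3.** *Let $P,Q\in\mathcal D(M)$. There exist $c,n_0>0$, depending on $P,Q,\alpha,d,r$, such that every honest interval $C_n$ with $n\ge n_0$ satisfies the following under $(P,Q)$.*

*(i) If $P\ne Q$, then $\mathbb E\,\lambda(C_n)\ge cn^{-1/2}$.*

*(ii) If $P\ne Q$ and $r\ge2$, then $\mathbb E\,\lambda(C_n)\ge cn^{-4/d}$.*

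*(iii) If $P=Q$, then $\mathbb E\,\lambda(C_n)\ge cn^{-2r/d}$.*

The second term of $\varepsilon_n$ is negligible as soon as
$$
\frac{\rho(s+1)}{2s+d}>\frac12\wedge\frac{2\rho}d. \tag{6}
$$
For $r\ge2$, this means $s>d/2-2$ when $d\le8$, and $s>d/(d-4)$ when $d\ge8$. Thus $s>2$ suffices in every dimension. For $1<r<2$, and for $r=1$ with $d\ge5$, condition (6) holds for all large $s$. Theorems 2 and 3 immediately give the following.

**Corollary 2.** *Let $M>1$, and let $s\in(0,\bar s]$ satisfy (6). Then, with constants independent of $n$,*
$$
\inf_{C_n\ \mathrm{honest}}\ \sup_{P,Q\in\mathcal H(s,M)}\mathbb E\,\lambda(C_n)\asymp n^{-1/2}+n^{-2\rho/d}\qquad\text{for all large }n,
$$
*and $C_n^\star$ attains this rate. If $r\ge2$, this is also the order of the shortest honest expected length at each fixed pair of distinct $P,Q\in\mathcal H(s,M)$.*

## 5 Asymptotic Efficiency

We now compare honest intervals with the Wald interval, whose length is $2z_\alpha\sigma/\sqrt n$. Say that a sequence $(C_n)$ *attains the constant* $\ell\in[0,\infty)$ at $(P,Q)$ if, under that pair,
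$$\sqrt n\,\lambda(C_n)\le2\ell\sigma+o_p(1).$$

**Theorem 4.** *Let $r>1$, and let $P,Q\in\mathcal D(M)$ be distinct.*

*(i) If an honest sequence attains $\ell$ at $(P,Q)$, then $\ell\ge z_\alpha$. If moreover $r\ge2$, then $d\le8$, and $\ell>z_\alpha$ when $d=8$.*

*(ii) Suppose $d<4\rho$ and $P,Q\in\mathcal H(s,M)$, where $s\in(0,\bar s]$ satisfies (6). Then $C_n^\star$, with $\beta=\alpha/(5\log n)$, is honest and attains $z_\alpha$ at $(P,Q)$.*

*(iii) In any dimension, if $P,Q\in\mathcal H(s,M)$ with $s\in(0,\bar s]$ and $\rho(s+1)/(2s+d)>1/2$, then $\sqrt n\,(\bar Z-T(P,Q))\rightsquigarrow N(0,\sigma^2)$.*

For $r=2$ and $d\le7$, part (ii) uses the same smoothness threshold as the asymptotic intervals of Manole et al. (2024). It dispenses with regularity of the optimal map, and adds finite-sample coverage for all distributions at no asymptotic cost. Part (iii) shows that the rate $n^{-4/d}$ for $d\ge9$ is caused by honesty alone, since root-$n$ estimation remains possible for sufficiently smooth densities.

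## 6 Conclusion and Discussion

Assumption-free inference for the Wasserstein cost can exploit smoothness in every dimension. In high dimension, smoothness doubles the exponent of the rate, and no amount of smoothness does more.

Some cases remain open. We have not shown that Theorem 2 is sharp when (6) fails, which includes $r=1$ with $d\le4$. For $r>2$, our upper and lower bounds do not match at pairs with $P=Q$. The constant $K$ can be traced through the proofs but is large, and we make no claim of computational efficiency. A practical version of the interval, and an extension to unbounded supports, would both be of interest.

## Appendix A. Preliminary Technical Results

Let $\mathcal C(L)$ be the set of $\phi:\mathbb R^d\to\mathbb R$ such that $\phi-|\cdot|^2/2$ is convex and $|\xi|\le L(1+|x|)$ for all $\xi\in\partial\phi(x)$. Constants in this appendix may depend on $L$. For $\phi\in\mathcal C(L)$ with convex conjugate $\phi^*$, and $\tau>0$, define
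$$
G(x,\xi)=\phi(x)+\phi^*(\xi)-x\cdot\xi,\qquad S_{x,\tau}=\{\xi:G(x,\xi)\le\tau^2\},
$$
$$
\|v\|_{x,\tau}=\tau^{-2}\max_{\xi,\xi'\in S_{x,\tau}}v\cdot(\xi-\xi').
$$
The function $G(x,\cdot)$ is convex and nonnegative, and vanishes on $\partial\phi(x)$. Strong convexity gives $G(x,\xi)\le|\xi-\xi_0|^2/2$ for $\xi_0\in\partial\phi(x)$. Every nonzero $\xi\in S_{x,\tau}$ satisfies $|\xi|\le\phi(x+\xi/|\xi|)-\phi(x)+\tau^2$. Hence $\|\cdot\|_{x,\tau}$ is a norm, and for $\tau\le1$,
$$
|v|\le\|v\|_{x,\tau}\lesssim\tau^{-2}(1+|x|)|v|. \tag{7}
$$

The balls of these norms play the role of Macbeath regions, and Lemma 3 below is a functional form of the economical cap covering (Brönnimann, Chazelle and Pach, 1993; Arya, da Fonseca and Mount, 2017). We prove the form we need using the log-Laplace transform (Klartag, 2006; Bubeck and Eldan, 2019) and slowly varying metrics (Hörmander, 1983, Section 1.4).

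**Lemma 2.** *Let $\phi\in\mathcal C(L)$, $\tau\in(0,1]$ and $\xi_0\in\partial\phi(x)$.*

*(i) For all $\xi,v$, we have $|v\cdot(\xi-\xi_0)|\le(\tau^2\vee G(x,\xi))\|v\|_{x,\tau}$. Also, $\|v\|_{x,t\tau}\le\|v\|_{x,\tau}$ for $t\ge1$.*

*(ii) If $\|v\|_{x,\tau}\le1$, then $0\le\phi(x+v)-\phi(x)-\xi_0\cdot v\le\tau^2\|v\|_{x,\tau}$.*

*(iii) If $\|y-x\|_{x,\tau}\le1/2$, then $\frac12\|\cdot\|_{x,\tau}\le\|\cdot\|_{y,\tau}\le2\|\cdot\|_{x,\tau}$.*

*(iv) There is a smooth convex function $\phi_\tau$ on $\mathbb R^d$ with $|\nabla\phi_\tau(x)|\lesssim1+|x|$ and $v^\top\nabla^2\phi_\tau(x)v\asymp\tau^2\|v\|_{x,\tau}^2$ for all $x,v$. With $\Omega'=[-1,2]^d$, it satisfies*
$$
\int_{\Omega'}\Delta\phi_\tau\lesssim1,\qquad\int_{\Omega'}\sqrt{\det\nabla^2\phi_\tau}\lesssim1. \tag{8}
$$

**Proof.** Convexity of $G(x,\cdot)$ gives
$$
S_{x,t\tau}-\xi_0\subseteq t^2(S_{x,\tau}-\xi_0),\qquad t\ge1, \tag{9}
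$$
which implies (i). Part (ii) follows from (i) and the identity
$$\phi(x+v)-\phi(x)-\xi_0\cdot v=\sup_\xi\{v\cdot(\xi-\xi_0)-G(x,\xi)\}.$$

For (iii), put $v=y-x$, so that
$$G(y,\xi)-G(x,\xi)=[\phi(y)-\phi(x)-\xi_0\cdot v]-v\cdot(\xi-\xi_0).$$
The bracket lies in $[0,\tau^2/2]$, and the last term is at most $(\tau^2\vee G(x,\xi))/2$ in absolute value. Thus $S_{x,\tau}\subseteq S_{y,\sqrt2\tau}$ and $S_{y,\tau}\subseteq S_{x,\sqrt2\tau}$. The claim follows from (9).

For (iv), let
$$\phi_\tau(x)=\tau^2\log\int e^{(x\cdot\xi-\phi^*(\xi))/\tau^2}d\xi.$$
Then $\nabla\phi_\tau(x)=\mathbb E\,\Xi$ and $\nabla^2\phi_\tau(x)=\tau^{-2}\operatorname{Cov}\Xi$, where $\Xi$ has density proportional to $e^{-G(x,\cdot)/\tau^2}$. By (9), the set $\{G(x,\cdot)\le t\tau^2\}$ has volume at most $t^d\lambda(S_{x,\tau})$ for $t\ge1$. So the normalizing constant is of order $\lambda(S_{x,\tau})$, and $\mathbb E(\tau^2\vee G(x,\Xi))^2\lesssim\tau^4$. By (i),
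$$\mathbb E|v\cdot(\Xi-\xi_0)|^2\lesssim\tau^4\|v\|^2_{x,\tau}.$$
Together with (7), this gives the gradient bound and the upper Hessian bound.

By John's theorem, $S_{x,\tau}$ contains an ellipsoid whose $d$-fold dilate about its center contains $S_{x,\tau}$. The law of $\Xi$ dominates a constant multiple of the uniform law on this ellipsoid. Hence $\operatorname{Var}(v\cdot\Xi)\gtrsim\tau^4\|v\|^2_{x,\tau}$, which is the lower Hessian bound.

The first bound in (8) follows from the divergence theorem. Since $\nabla\phi_\tau$ is injective, $\int_{\Omega'}\det\nabla^2\phi_\tau=\lambda(\nabla\phi_\tau(\Omega'))\lesssim1$. The Cauchy–Schwarz inequality gives the second bound. ∎

For smooth $\Psi\in\mathcal C(L)$, define $d_\Psi(x,x')$ as the infimum of $\int_0^1(\dot\gamma_t^\top\nabla^2\Psi(\gamma_t)\dot\gamma_t)^{1/2}dt$ over absolutely continuous curves in $\mathbb R^d$ from $x$ to $x'$. This is a metric.

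**Lemma 3.** *Let $\Psi\in\mathcal C(L)$ be smooth. For each $\tau\in(0,1]$ there exist convex bodies $E_a\subseteq\Omega$, called cells, and a partition of unity $(\zeta_a)$, both indexed by a finite set $\mathcal A_\tau$, with the following properties.*

*(i) $|\mathcal A_\tau|\lesssim\tau^{-d}$ and $I((\zeta_a))\lesssim\tau^{-2}$.*

*(ii) $\zeta_a$ vanishes outside $E_a$, and is within constant factors of a log-concave function on $E_a$.*

*(iii) On $E_a$, $\Psi$ is within $\tau^2$ of an affine function. The $d_\Psi$-diameter of $E_a$ is at most $2\tau$.*

*(iv) If $\tau\le1/2$, each cell of scale $\tau$ meets $O(1)$ cells of scale $2\tau$.*

**Proof.** We apply Lemma 2 to $\Psi$, and write $\mathcal B_x(t)=\{y:\|y-x\|_{x,\tau}\le t\}$. For $a\in\Omega$, the ball $\mathcal B_a(1/16)$ lies in $\Omega'$ by (7). By Lemma 2(iii) and (iv),
$$\int_{\mathcal B_a(1/16)}\sqrt{\det\nabla^2\Psi_\tau}\gtrsim\tau^d.$$
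By (8), any disjoint family of such balls has $O(\tau^{-d})$ members. Let $\mathcal A_\tau\subseteq\Omega$ be the set of centers of a maximal disjoint family. On $\Omega$, define
$$
E_a=\Omega\cap\mathcal B_a(1/2),\qquad b_a(x)=(1-2\|x-a\|_{a,\tau})_+^2,\qquad\zeta_a=b_a\Big/\sum_{a'}b_{a'} .
$$

If two balls of radius at most $1/2$ meet, the norms at their centers are within a factor $4$, by Lemma 2(iii). This has two consequences for each $x\in\Omega$.

First, $\mathcal B_x(1/16)$ meets some $\mathcal B_a(1/16)$, by maximality. Then $\|x-a\|_{a,\tau}\le5/16$, so $b_a(x)\ge(3/8)^2$.

Second, if $\mathcal B_a(1/2)$ meets $\mathcal B_x(1/2)$, then $\mathcal B_a(1/16)$ lies in $\mathcal B_x(3)$ and contains a translate of $\mathcal B_x(1/64)$. Comparing volumes,
$$
\mathcal B_x(1/2)\text{ meets at most }192^d\text{ cells}. \tag{10}
$$

Thus $\sum_ab_a\asymp1$ on $\Omega$. Since $b_a$ is log-concave, (ii) follows. By Lemma 2(i), $E_a$ lies in the ball of radius $1/2$ about $a$ at scale $2\tau$. So (10) at that scale gives (iv).

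Almost everywhere, $|\nabla\sqrt{b_a}|^2\lesssim\tau^{-2}\Delta\Psi_\tau\,\mathbf 1_{E_a}$, by Lemma 2(iii) and (iv). The vector $(\sqrt{\zeta_a})_a$ is the normalization of $(\sqrt{b_a})_a$, whose Euclidean norm is at least $3/8$. Hence (10) gives $\sum_a|\nabla\sqrt{\zeta_a}|^2\lesssim\tau^{-2}\Delta\Psi_\tau$, and (8) completes the proof of (i).

Finally, let $F$ be $\Psi$ minus its tangent plane at $a$. By Lemma 2(ii), $0\le F\le\tau^2$ on $\mathcal B_a(1)$. For $a+v\in E_a$, the straight segment and convexity give
$$d_\Psi^2(a,a+v)\le\nabla F(a+v)\cdot v\le F(a+2v)-F(a+v)\le\tau^2.$$
This proves (iii). ∎

The next lemma combines the Brascamp–Lieb inequality with the linear interpolation argument of Peyre (2018). Let $W_{q,\Psi}$ denote the $q$-Wasserstein distance for the metric $d_\Psi$.

**Lemma 4.** *Let $E$ be a convex body of $d_\Psi$-diameter $O(\tau)$, on which $\Psi$ is within $O(\tau^2)$ of an affine function. Let $\nu\ll\mu$ be distributions on $E$. Then*
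$$W_{\rho,\Psi}^\rho(\mu,\nu)\lesssim\tau^\rho H(\mu,\nu).$$
*Suppose further that the density of $\mu$ is a log-concave function times a function whose ratio of supremum to infimum is $O(\kappa)$, with $1\le\kappa<\infty$. Then*
$$W_{2,\Psi}^2(\mu,\nu)\lesssim\kappa\tau^2H^2(\mu,\nu).$$

**Proof.** A maximal coupling gives the first claim, since total variation is at most $H$.

For the second, we use the inequality of Brascamp and Lieb (1976, Theorem 4.1). If $\mu_0\propto be^{-V}$, where $b$ is log-concave and $V$ is smooth with positive definite Hessian, then
$$\operatorname{Var}_{\mu_0}u\le\int\nabla u^\top(\nabla^2V)^{-1}\nabla u\,d\mu_0$$
for smooth $u$. A nonsmooth, compactly supported $b$ is covered by approximating $-\log b$ with smooth convex functions.

Take $b$ to be the log-concave factor of $\mu$, and $V$ to be $\Psi/\tau^2$ minus an affine function, so that $V=O(1)$ on $E$. Then $d\mu/d\mu_0$ has ratio of supremum to infimum $O(\kappa)$. Since $\operatorname{Var}_\mu u=\min_c\int(u-c)^2d\mu$, we obtain
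$$
\operatorname{Var}_\mu u\lesssim\kappa\tau^2\int\nabla u^\top(\nabla^2\Psi)^{-1}\nabla u\,d\mu. \tag{11}
$$

Let $\varphi=d\nu/d\mu$ and $H=H(\mu,\nu)$. Let $a_0$ be $\varphi-1$ clipped to $[-1/4,1/4]$, and set $a=a_0-\mu a_0$, so that $|a|\le1/2$. Since $(\sqrt\varphi-1)^2\asymp|\varphi-1|^2\wedge|\varphi-1|$, we have
$$\mu a_0^2\lesssim H^2,\qquad|\mu a_0|\le\mu|\varphi-1-a_0|\lesssim H^2.$$
Put $\mu_t=(1+ta)\mu$ for $t\in[0,1]$. Then $\mu a^2\lesssim H^2$, and $\mu_1$ is within $O(H^2)$ of $\nu$ in total variation. In particular, $W^2_{2,\Psi}(\mu_1,\nu)\lesssim\tau^2H^2$.

By (11) and the Riesz representation theorem, there is a vector field $v$ such that
$$\int ua\,d\mu=\int\nabla u\cdot v\,d\mu\ \text{ for all smooth }u,\qquad\int v^\top\nabla^2\Psi\,v\,d\mu\lesssim\kappa\tau^2H^2.$$
Thus $(\mu_t)$ is a weakly continuous solution of the continuity equation on $\mathbb R^d$, with square-integrable velocity $v_t=v/(1+ta)$. For any such solution, the superposition principle (Ambrosio, Gigli and Savaré, 2008, Theorem 8.2.1) provides a random absolutely continuous curve with $\gamma_t\sim\mu_t$ and $\dot\gamma_t=v_t(\gamma_t)$. Therefore
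$$
W_{2,\Psi}^2(\mu,\mu_1)\le\int_0^1\!\!\int\frac{v^\top\nabla^2\Psi\,v}{1+ta}\,d\mu\,dt\lesssim\kappa\tau^2H^2 .
$$
The triangle inequality completes the proof. ∎

## Appendix B. Proof of Theorem 1 and Corollary 1

Let $D$ be the slack of $(\hat f,\hat g)$.

**Step 1: Smoothing the cost.** There is a constant $L\ge1$ such that for each $j$ there is an $L$-Lipschitz function $h_j$ on $\mathbb R^d$ with two properties. Its gradient is Lipschitz with constant $L_j=L\tau_j^{\rho-2}$, and $|h_j(z)-|z|^r|\le\tau_j^\rho$ for $|z|\le\sqrt d$. Indeed, take $|z|^r$ if $r\ge2$, or $(|z|^2+\tau_j^2)^{r/2}$ if $r<2$, and multiply by a fixed smooth cutoff equal to one on $\{|z|\le2\sqrt d\}$.

For $x\in\mathbb R^d$ and $y\in\Omega$, define
$$
\phi_j^y(x)=|x|^2-\frac{h_j(x-y)-\hat g(y)}{L_j},\qquad\phi_j=\max_{y\in\Omega}\phi_j^y,\qquad D_j(x,y)=L_j\big(\phi_j(x)-\phi_j^y(x)\big).
$$
Each $\phi_j^y$ is a $C^1$ member of $\mathcal C(2)$, so $\phi_j\in\mathcal C(2)$. We have $D_j\ge0$. Since $\hat f$ and $\hat g$ are conjugate, $|D_j-D|\le2\tau_j^\rho$ on $\Omega^2$.

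The tangent plane of $\phi_j^y$ at $x$ lies below $\phi_j$. Writing $G_j$ for the function $G$ associated with $\phi_j$, it follows that
$$
G_j\big(x,\nabla\phi_j^y(x)\big)\le D_j(x,y)/L_j. \tag{12}
$$

**Step 2: A metric adapted to the slack.** Using Lemma 2(iv), define
$$
\Psi=\tfrac12|\cdot|^2+\sum_{j=0}^J(j+1)^{-2}(\phi_j)_{\tau_j}.
$$
The weights are summable, so $\Psi\in\mathcal C(L')$ for some $L'$ depending only on $d$.

Fix $j$, $y\in\Omega$ and an absolutely continuous curve $\gamma$. For almost every $t$, the derivative of $\phi_j(\gamma_t)$ equals $\xi_0\cdot\dot\gamma_t$ for any $\xi_0\in\partial\phi_j(\gamma_t)$. Apply Lemma 2(i) to $\phi_j$ with $\xi=\nabla\phi_j^y(\gamma_t)$, and use (12). With the norm associated with $\phi_j$, this gives
$$
\Big|\frac d{dt}\log\Big(\tau_j^2+\frac{D_j(\gamma_t,y)}{L_j}\Big)\Big|\le\|\dot\gamma_t\|_{\gamma_t,\tau_j}\lesssim\frac{j+1}{\tau_j}\big(\dot\gamma_t^\top\nabla^2\Psi(\gamma_t)\dot\gamma_t\big)^{1/2}.
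$$
On $\Omega^2$ we have $L_j\tau_j^2+D_j\asymp\tau_j^\rho+D$. Integrating, we obtain for all $x,x',y\in\Omega$ and all $j$,
$$
\tau_j^\rho+D(x,y)\le C\exp\Big\{\frac{C(j+1)\,d_\Psi(x,x')}{\tau_j}\Big\}\big(\tau_j^\rho+D(x',y)\big). \tag{13}
$$
Exchanging the two variables gives a function $\Psi'$ for which the analogous inequality holds in $y$.

**Step 3: The partitions.** Apply Lemma 3 to $\Psi$ at the scales $\tau_0,\dots,\tau_J$, with index sets $\mathcal A_0,\dots,\mathcal A_J$. Let $\mathcal A_{J+1}$ index the single cell $\Omega$, with $\zeta\equiv1$. This cell satisfies the geometric conditions of Lemma 4 with $\tau=1$.

Let $\mathcal X_j$ consist of the nonzero products $\zeta_a\zeta_{a'}$ with $a\in\mathcal A_j$ and $a'\in\mathcal A_{j+1}$. Lemma 3(i) and (iv) bound its size. Also,
$$\sum_{a,a'}|\nabla\sqrt{\zeta_a\zeta_{a'}}|^2\le2\sum_a|\nabla\sqrt{\zeta_a}|^2+2\sum_{a'}|\nabla\sqrt{\zeta_{a'}}|^2.$$
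Thus (4) holds. Define $\mathcal Y_j$ from $\Psi'$ in the same way.

**Step 4: A multiscale coupling.** Write $H_j=H_{\mathcal X_j}(P,\hat P)$. Let $\hat P_\zeta=\zeta\hat P/\hat P\zeta$, which is well defined because $\hat P$ has full support. Set
$$
P^{(j)}=\sum_{a\in\mathcal A_j}(P\zeta_a)\hat P_{\zeta_a},\qquad P^{(j,j+1)}=\sum_{\zeta\in\mathcal X_j}(P\zeta)\hat P_\zeta .
$$
We couple consecutive terms of the sequence
$$P,\ P^{(0)},\ P^{(0,1)},\ P^{(1)},\ \dots,\ P^{(J,J+1)},\ P^{(J+1)}=\hat P.$$
For $a\in\mathcal A_0$, the measures $\zeta_aP$ and $(P\zeta_a)\hat P_{\zeta_a}$ have equal mass and are supported in $E_a$. So $P$ and $P^{(0)}$ can be coupled at $d_\Psi$-distance at most $2\tau_0$.

Now fix $j$. Regard $p(a,a')=P(\zeta_a\zeta_{a'})$ and $q(a,a')=\hat P(\zeta_a\zeta_{a'})$ as distributions on $\mathcal A_j\times\mathcal A_{j+1}$. Then
$$
P^{(j,j+1)}=\sum_ap(a)\nu_a,\qquad\nu_a=\sum_{a'}p(a'|a)\hat P_{\zeta_a\zeta_{a'}},\qquad\hat P_{\zeta_a}=\sum_{a'}q(a'|a)\hat P_{\zeta_a\zeta_{a'}} .
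$$
Let $\tilde q(a,a')=p(a)q(a'|a)$. The distance $H(\tilde q,q)$ equals the Hellinger distance between the first marginals of $p$ and $q$, so it is at most $H_j$. By data processing and the triangle inequality,
$$
\sum_ap(a)H^2(\nu_a,\hat P_{\zeta_a})\le H^2(p,\tilde q)\le4H_j^2 .
$$

Apply Lemma 4 on each $E_a$ with $\mu=\hat P_{\zeta_a}$ and $\nu=\nu_a$, and mix the couplings with weights $p(a)$. Under the resulting coupling of $P^{(j)}$ and $P^{(j,j+1)}$, the $d_\Psi$-distance is $O(\tau_j)$ almost surely. Its $L^\rho$ norm is $O(\tau_jH_j^{1/\rho})$ if we use the first bound of Lemma 4, and $O(\tau_j\sqrt\kappa H_j)$ if we use the second. We choose the better of the two. Conditioning on $a'$ instead of $a$ gives a coupling of $P^{(j,j+1)}$ and $P^{(j+1)}$ with the same properties.

By gluing, we obtain $X\sim P$, $\hat X\sim\hat P$ and random variables $\delta_j\ge0$ such that
$$
d_\Psi(X,\hat X)\le2\tau_0+\sum_{j=0}^J\delta_j,\qquad\delta_j\lesssim\tau_j,\qquad\|\delta_j\|_{L^\rho}\lesssim\tau_j\,\omega(H_j). \tag{14}
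$$
Construct $Y,\hat Y,\delta_j'$ analogously. Glue the two constructions along an optimal coupling of $(\hat P,\hat Q)$, so that $D(\hat X,\hat Y)=0$.

**Step 5: Conclusion.** Let $\Sigma=\tau_0+\sum_j(j+1)(\delta_j+\delta_j')$. We claim that $D(X,Y)\lesssim\Sigma^\rho$. This is clear if $\Sigma>1$, since $D\le2B$.

Otherwise, let $k$ be the least index with $\tau_k\ge\Sigma$, so that $\tau_k\le2\Sigma$. Splitting the sum in (14) at $j=k/2$ gives
$$
d_\Psi(X,\hat X)\lesssim2^{-k/2}\tau_k+\frac{\Sigma}{k+1}\lesssim\frac{\tau_k}{k+1}.
$$
The same bound holds for $d_{\Psi'}(Y,\hat Y)$. Applying (13) at level $k$ in each variable yields
$$D(X,Y)\lesssim\tau_k^\rho+D(\hat X,\hat Y)\lesssim\Sigma^\rho.$$
By (2), the remainder in (5) lies between $0$ and $\mathbb E D(X,Y)\lesssim\|\Sigma\|_{L^\rho}^\rho$. Minkowski's inequality and (14) complete the proof. ∎

**Proof of Corollary 1.** For any partition of unity $\mathcal X$, we claim that
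$$
H_{\mathcal X}^2(P,\hat P)\le\chi^2_{\mathcal X}:=\sum_\zeta\frac{(P\zeta-\hat P\zeta)^2}{\hat P\zeta}\le4\kappa\,\eta(P,\hat P)^2I(\mathcal X). \tag{15}
$$
The first inequality is elementary. For the second, let $a_\zeta=(P\zeta-\hat P\zeta)/\hat P\zeta$ and $u=\sum a_\zeta\zeta$, so that $\chi_{\mathcal X}^2=Pu-\hat Pu$. The density of $\hat P$ is at least $1/\kappa$. By the Cauchy–Schwarz inequality,
$$\int|\nabla u|\le2\Big(\int\sum_\zeta a_\zeta^2\zeta\Big)^{1/2}I(\mathcal X)^{1/2}\le2\big(\kappa\chi_{\mathcal X}^2I(\mathcal X)\big)^{1/2}.$$
This proves (15). Now apply Theorem 1 with $J=\lceil\log_2(1/\eta)\rceil$. ∎

## Appendix C. Proofs of Lemma 1, Theorem 2 and Proposition 1

### C.1 Proof of Lemma 1

Write $p_\zeta=P\zeta$, $q_\zeta=\hat P\zeta$, $e=\sqrt N/m=Nq_*$, and
$$\Theta=\sum_\zeta\frac{(p_\zeta-q_\zeta)^2}{q_\zeta\vee q_*}.$$
When $q_\zeta\ge q_*$, we have $(\sqrt{p_\zeta}-\sqrt{q_\zeta})^2\le(p_\zeta-q_\zeta)^2/q_\zeta$. When $q_\zeta<q_*$, we have
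$$(\sqrt{p_\zeta}-\sqrt{q_\zeta})^2\le|p_\zeta-q_\zeta|\le(p_\zeta-q_\zeta)^2/q_*+q_*/4.$$
Hence $H_{\mathcal X}^2(P,\hat P)\le\Theta+e$.

Let $\Gamma$ be the covariance matrix of the vector $(\zeta(X_1)/\sqrt{q_\zeta\vee q_*})_\zeta$. By Jensen's inequality, $(\sum c_\zeta\zeta)^2\le\sum c_\zeta^2\zeta$ for all real $c_\zeta$. So $\Gamma\preceq\operatorname{diag}(p_\zeta/(q_\zeta\vee q_*))$, and its Frobenius norm satisfies
$$
F:=\frac{\|\Gamma\|_{\mathrm F}}m\le\frac{\sqrt N+\sqrt{\Theta/q_*}}m=e+\sqrt{\Theta e}\le\sqrt{2e(\Theta+e)}.
$$
We have $\mathbb EU=\Theta$. Hoeffding's decomposition gives
$$\operatorname{Var}U\le\frac{4\Theta\|\Gamma\|_{\mathrm F}}{m}+\frac{2\|\Gamma\|_{\mathrm F}^2}{m(m-1)}\le4\Theta F+4F^2\le14\,e^{1/2}(\Theta+e)^{3/2}.$$

Let $A=(56/b)^2$. By Chebyshev's inequality, $|U-\Theta|\le(\Theta+Ae)/2$ with probability at least $1-56/\sqrt A=1-b$. On this event $\Theta\le2U+Ae$, which proves the first claim. The second follows from $\mathbb E(U\vee0)\le\Theta+\sqrt{\operatorname{Var}U}\lesssim\Theta+e$. ∎

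### C.2 Proof of Theorem 2

**Step 1: Coverage.** Condition on the pilot. The $Z_i$ are i.i.d., take values in an interval of length $2B$, and have mean $\mu_Z=P\hat f+Q\hat g$. Let $\sigma_Z^2$ be their variance. By Maurer and Pontil (2009, Theorem 10), with probability at least $1-\beta$,
$$\sigma_Z\le\hat\sigma+2B\sqrt{2\log(1/\beta)/(m-1)}.$$

Suppose $\sigma_Z\sqrt m\ge2B/\beta$. The Berry–Esseen theorem, with constant at most $1/2$ (Shevtsova, 2011), gives
$$\mathbb P\big(|\bar Z-\mu_Z|>z_{\alpha-4\beta}\sigma_Z/\sqrt m\big)\le\alpha-4\beta+\frac{2B}{\sigma_Z\sqrt m}\le\alpha-3\beta.$$
Otherwise, Chebyshev's inequality gives $\mathbb P(|\bar Z-\mu_Z|>2B\beta^{-3/2}/m)\le\beta\le\alpha-3\beta$. In both cases, $|\bar Z-\mu_Z|\le w$ with probability at least $1-\alpha+2\beta$.

Since $\sum_j\beta_j\le\beta$, Lemma 1 and Theorem 1 give $0\le T(P,Q)-\mu_Z\le\hat R$ with probability at least $1-2\beta$. A union bound proves (i), for any pilot with full support.

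In the remaining steps, constants may depend on $s$, $M$ and the basis. We may assume that $n$ is large, since $\lambda(C_n^\star)\le B$.

**Step 2: Accuracy of the pilot.** Let $(\psi_{jk})$ be the basis, with the scaling functions counted as the lowest level. We use the following standard properties.

- The wavelets integrate to zero, and $\|\sum_k|\psi_{jk}|\|_\infty\lesssim2^{jd/2}$.
- The functions at level $j$ are supported in subcubes of $\Omega$ of side $O(2^{-j})$, which have bounded overlap.
- The coefficients of the density $p$ of $P$ satisfy $|\theta_{jk}|\lesssim2^{-j(s+d/2)}$.

The $L^1$ Poincaré inequality on the supporting cubes gives, for Lipschitz $u$ with $\int_\Omega u=0$,
$$
\sum_k|\langle u,\psi_{jk}\rangle|\lesssim2^{j(d/2-1)}\int|\nabla u|. \tag{16}
$$

At the levels used by the estimator, $\psi_{jk}(X_1)$ has variance at most $M$ and is bounded by $O(\sqrt{n_1})$. By Bernstein's inequality, all $O(n)$ empirical coefficients at these levels are within $t_n$ of their targets, except with probability $O(ne^{-c\log^{3/2}n})$. On this event, the thresholded coefficients have error $O(t_n\wedge2^{-j(s+d/2)})$ at every level.

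Summing over levels, the estimator is within $O(t_n^{2s/(2s+d)})=o(1)$ of $p$ in supremum norm. In particular, it is positive. By (16),
$$
\eta(P,\hat P)\lesssim\sum_j2^{j(d/2-1)}\big(t_n\wedge2^{-j(s+d/2)}\big)\lesssim\eta_n:=n^{-\frac{s+1}{2s+d}}\log^3n .
$$
The same holds for $Q$. Let $\mathcal E$ be the event that these bounds hold for both samples. Then $\kappa\lesssim1$ on $\mathcal E$, and $\mathbb P(\mathcal E^c)\le n^{-2}$.

**Step 3: The remainder.** On $\mathcal E$, Lemma 1, (4) and (15) give
$$\mathbb E[\bar H^2(\mathcal X_j,\beta_j)\mid\text{pilot}]\lesssim\eta_n^2\tau_j^{-2}+(j+1)^4\beta^{-2}\tau_j^{-d/2}n^{-1}.$$
Using $\omega(t)\le\sqrt\kappa\,t$ and Minkowski's inequality,
$$
\mathbb E[\hat R\mid\text{pilot}]^{1/\rho}\lesssim\tau_0+J^2\eta_n+\frac1{\beta\sqrt n}\sum_{j=0}^J(j+1)^3\tau_j^{1-d/4}.
$$
If $d\le4$, the sum is $O(\log^4n)$. If $d\ge5$, it is $O(\tau_0^{1-d/4})=O(n^{1/2-2/d})$. Hence, on $\mathcal E$ and with a constant independent of $\beta$,
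$$
\mathbb E[\hat R\mid\text{pilot}]\lesssim(\varepsilon_n/\beta)^\rho. \tag{17}
$$

**Step 4: The linear term.** We have $\mathbb E[w\mid\text{pilot}]\lesssim_{\alpha,\beta}\sigma_Zn^{-1/2}+n^{-1}$. For $r=1$ it suffices that $\sigma_Z\le B$.

Let $r>1$, and let $\hat\pi$ be an optimal coupling of the pilot pair. On $\mathcal E$, the Poincaré inequality on $\Omega$ and (3) give
$$
\operatorname{Var}_P\hat f\lesssim\int|\nabla\hat f|^2d\hat P\lesssim\int|x-y|^{2(r-1)}d\hat\pi\lesssim T(\hat P,\hat Q)^{2-2/\rho}.
$$
The last step uses Jensen's inequality if $r\le2$, and boundedness of $\Omega$ if $r\ge2$. The same bound holds for $\operatorname{Var}_Q\hat g$.

Corollary 1, applied to the pilot pair $(\hat P,\hat P)$ with zero potentials, gives $T(P,\hat P)\lesssim\varepsilon_n^\rho$. Likewise $T(Q,\hat Q)\lesssim\varepsilon_n^\rho$. By the triangle inequality for $W_r$,
$$\sigma_Z\lesssim T(P,Q)^{1-1/\rho}+\varepsilon_n^{\rho-1}.$$
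Since $\varepsilon_n\ge n^{-1/2}$, this bound, (17) and $\mathbb P(\mathcal E^c)\le n^{-2}$ prove (ii). ∎

### C.3 Proof of Proposition 1

Coverage was shown in Step 1 above. Let $A=\chi^2(P,\hat P)+\chi^2(Q,\hat Q)$. By data processing, the sum in Lemma 1 is at most $A$ for every partition. Using $\omega(t)\le t^{1/\rho}$ and Minkowski's inequality,
$$
(\mathbb E\hat R)^{1/\rho}\lesssim_\beta\tau_0+A^{1/(2\rho)}\log n+n^{-1/(2\rho)}\sum_j(j+1)^3\tau_j^{1-d/(4\rho)}.
$$
For $d>4\rho$, the last term is $O(n^{-2/d})$. Finally, $w\lesssim_{\alpha,\beta}n^{-1/2}\le n^{-2\rho/d}$. ∎

## Appendix D. Proofs of Theorems 3 and 4

Extend the first sample to an i.i.d. sequence $X_1,\dots,X_N$, where $N=K_0n^2$ for an integer $K_0>2/(1-2\alpha)$. Let $P_N$ be its empirical measure. The interval $C_n$ still uses only the first $n$ terms.

**Lemma 5.** *If $C_n$ is honest, then for all $P,Q$, we have $\mathbb P(T(P_N,Q)\in C_n)\ge1-\alpha-1/K_0$.*

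**Proof.** Draw indices $I_1,\dots,I_n$ uniformly from $\{1,\dots,N\}$ with replacement. Given $X_1,\dots,X_N$, the points $X_{I_i}$ are i.i.d. from $P_N$. So the interval computed from them and $Y_1,\dots,Y_n$ covers $T(P_N,Q)$ with probability at least $1-\alpha$. The indices are distinct with probability at least $1-1/K_0$. Given that they are, $(P_N,X_{I_1},\dots,X_{I_n})$ has the law of $(P_N,X_1,\dots,X_n)$. ∎

The next lemma rests on a volume bound for the set where the slack is small. Carlier, Pegon and Tamanini (2023) use a related bound for nondegenerate costs.

**Lemma 6.** *Let $r\ge2$, and let $P,Q\in\mathcal D(M)$ be distinct, with potentials $(f,g)$. There is $c>0$ such that for all $N\ge1$ and $P',Q'\in\mathcal D(2M)$, the empirical measure $P_N'$ of $N$ draws from $P'$ satisfies*
$$
\mathbb E\,T(P_N',Q')\ge P'f+Q'g+cN^{-2/d},\qquad\operatorname{Var}T(P_N',Q')\le B^2/N .
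$$

**Proof.** Changing one observation changes the cost by at most $B/N$, so the Efron–Stein inequality gives the variance bound.

Let $D$ be the slack of $(f,g)$. If $D(y,y)=0$ for all $y$, then $g=-f$ and $|f(x)-f(y)|\le|x-y|^r$. This makes $f$ constant, contradicting $P\ne Q$. So for some $a>0$, the set $F=\{y\in\Omega:D(y,y)\ge2a\}$ has positive measure. Constants below may depend on $P,Q,M$.

Let $\tau^2\le a\wedge1$. Since $D$ is Lipschitz, $|x-y|\gtrsim1$ whenever $y\in F$ and $D(x,y)\le\tau^2$.

Apply Step 1 of Appendix B to $(f,g)$. For $r\ge2$ the functions $\phi=\phi_j$ and $\phi^y=\phi_j^y$ do not depend on $j$, and $D_j=D$ on $\Omega^2$. By (12), for each $x\in\Omega$ the injective map
$$y\mapsto\nabla\phi^y(x)=2x-(r/L)|x-y|^{r-2}(x-y)$$
sends $\{y\in F:D(x,y)\le\tau^2\}$ into $S_{x,\tau}$. Its Jacobian is bounded below on that set. By Lemma 2(iv), $\lambda(S_{x,\tau})\lesssim\tau^d\sqrt{\det\nabla^2\phi_\tau(x)}$. Integrating in $x$ and using (8),
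$$
\lambda\big\{(x,y)\in\Omega\times F:D(x,y)\le\tau^2\big\}\lesssim\tau^d .
$$

By (2) and a union bound,
$$
\mathbb E\,T(P_N',Q')-P'f-Q'g\ge\mathbb E\int\min_{i\le N}D(X_i,y)\,dQ'(y)\ge\tau^2\Big(\frac{\lambda(F)}{2M}-CN\tau^d\Big).
$$
Take $\tau$ to be a small multiple of $N^{-1/d}$. ∎

Below, $T=T(P,Q)$. For distinct $P,Q\in\mathcal D(M)$ with potentials $(f,g)$, and $t\in\mathbb R$, define
$$
dP^t=\Big(1+\frac{t(f-Pf)}{\sigma\sqrt n}\Big)dP,\qquad dQ^t=\Big(1+\frac{t(g-Qg)}{\sigma\sqrt n}\Big)dQ .
$$
For fixed $t$ and large $n$, these lie in $\mathcal D(2M)$, and
$$
T(P^t,Q^t)\ge P^tf+Q^tg=T+t\sigma/\sqrt n. \tag{18}
$$

### D.1 Proof of Theorem 3

(i) The $\chi^2$-divergence between the laws of the data under $(P^t,Q^t)$ and $(P,Q)$ is at most $e^{t^2}-1$. Choose $t>0$ so that their total variation distance is at most $(1-2\alpha)/2$. Under $(P,Q)$, the interval then contains both $T$ and $T(P^t,Q^t)$ with probability at least $(1-2\alpha)/2$. The claim follows from (18).

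(ii) By (i), we may assume $d\ge9$. By Lemma 5, $C_n$ contains both $T$ and $T(P_N,Q)$ with probability at least $(1-2\alpha)/2$. By Lemma 6 and Chebyshev's inequality, $T(P_N,Q)-T\ge cN^{-2/d}/2$ with probability tending to one. Hence, for some $c'>0$ and uniformly over honest intervals,
$$
\mathbb P\big(\lambda(C_n)\ge c'n^{-4/d}\big)\ge(1-2\alpha)/2-o(1). \tag{19}
$$

(iii) For small $c>0$, any $N$ balls of radius $cN^{-1/d}$ carry at most half the mass of $Q$. So $T(P_N,Q)\gtrsim_M N^{-r/d}$ always, while $T=0$. The claim follows from Lemma 5 as in (ii). ∎

### D.2 Proof of Theorem 4(i)

Suppose an honest sequence attains $\ell$. For $r\ge2$, inequality (19) rules out $d\ge9$.

**Step 1: The limit experiment.** Let
$$\Delta_n=\frac1{\sigma\sqrt n}\sum_{i\le n}\{f(X_i)+g(Y_i)-T\}.$$
Under $(P,Q)$, we have $\Delta_n\rightsquigarrow N(0,1)$, and the log-likelihood ratio of $(P^t,Q^t)$ is $t\Delta_n-t^2/2+o_p(1)$.

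If $(f_n,g_n)$ are the potentials of $(P^t,Q^t)$, then $T(P^t,Q^t)-T\le(P^t-P)f_n+(Q^t-Q)g_n$. Since $(f_n,g_n)\to(f,g)$ uniformly, this and (18) give
$$\sqrt n\,\big(T(P^t,Q^t)-T\big)/\sigma\to t.$$

Write the midpoint of $C_n$ as $T+\sigma\Lambda_n/\sqrt n$, with $\Lambda_n=\infty$ if $C_n$ is empty or unbounded. Along a subsequence, $(\Delta_n,\Lambda_n)$ converges in law on $\mathbb R\times[-\infty,\infty]$ to a pair $(\Delta,\Lambda)$ with law $\mathbb P_0$.

By Le Cam's third lemma (van der Vaart, 1998, Theorem 6.6), the limit law under $(P^t,Q^t)$ is $\mathbb P_t=e^{t\Delta-t^2/2}\,\mathbb P_0$. Under $\mathbb P_t$, we have $\Delta\sim N(t,1)$, and the conditional law of $\Lambda$ given $\Delta$ does not depend on $t$. The length bound persists under $(P^t,Q^t)$ by contiguity. Honesty and the portmanteau theorem therefore give
$$
\mathbb P_t(|\Lambda-t|\le\ell)\ge1-\alpha\qquad\text{for all }t. \tag{20}
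$$

**Step 2: The bound $\ell\ge z_\alpha$.** Let $\Gamma(u,\ell)$ be the $N(0,1)$ probability of $[u-\ell,u+\ell]$. For $\ell>0$, it is strictly decreasing in $|u|$. Place the prior $N(0,A)$ on $t$, and set $v=A/(1+A)$. Given $(\Delta,\Lambda)$, the posterior is $N(v\Delta,v)$. Thus (20) implies
$$
1-\alpha\le\mathbb E\,\Gamma\Big(\frac{\Lambda-v\Delta}{\sqrt v},\frac\ell{\sqrt v}\Big)\le\Gamma\Big(0,\frac\ell{\sqrt v}\Big). \tag{21}
$$
Letting $A\to\infty$ gives $\ell\ge z_\alpha$.

**Step 3: Dimension eight.** Let $r\ge2$ and $d=8$, and suppose $\ell=z_\alpha$. Then (21) forces $\Lambda-v\Delta\to0$ in probability as $A\to\infty$. Also, $(1-v)\Delta$ has mean zero and variance $1/(1+A)$. So $\Lambda-\Delta\to0$ in probability under the mixtures, and hence under $\mathbb P_{t_k}$ for some sequence $(t_k)$. It follows that
$$
\Lambda-t_k\rightsquigarrow N(0,1)\quad\text{under }\mathbb P_{t_k}. \tag{22}
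$$

Now fix $t$, and apply Lemmas 5 and 6 to $(P^t,Q^t)$. Since $N^{-2/8}=K_0^{-1/4}n^{-1/2}$,
$$\sqrt n\,\big(T(P^t_N,Q^t)-T\big)/\sigma=u_n+o_p(1)$$
for deterministic numbers $u_n\ge t+b$, where $b=cK_0^{-1/4}/\sigma$. The constant $c$ depends on neither $t$ nor $K_0$.

Along a further subsequence, $u_n\to u\in[t+b,\infty]$. If $u=\infty$, Lemma 5 gives $\mathbb P_t(\Lambda=\infty)\ge1-\alpha-1/K_0>\alpha$, contradicting (20). So $u$ is finite, and Lemma 5 gives
$$\mathbb P_t(|\Lambda-u|\le z_\alpha)\ge1-\alpha-1/K_0.$$

Take $t=t_k$ and let $k\to\infty$. The distribution functions in (22) converge uniformly, so
$$\Gamma(b,z_\alpha)\ge1-\alpha-1/K_0.$$
On the other hand, a Taylor expansion gives $\Gamma(b,z_\alpha)\le1-\alpha-c'b^2$ for small $b$ and some $c'>0$. Since $b^2$ is a constant multiple of $K_0^{-1/2}$, these two bounds are incompatible for large $K_0$. ∎

### D.3 Proof of Theorem 4(ii) and (iii)

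By Step 2 of Appendix C.2, the pilot densities converge uniformly in probability to those of $P$ and $Q$. By Section 2.1, $(\hat f,\hat g)\to(f,g)$ uniformly in probability. Hence $\sigma_Z\to\sigma$ and $\hat\sigma\to\sigma$ in probability. Also, $m/n\to1$.

For (ii), the choice $\beta=\alpha/(5\log n)$ gives $\sqrt n\,w\to z_\alpha\sigma$ in probability. Since $d<4\rho$ and (6) holds, (17) gives $\hat R=o_p(n^{-1/2})$. Honesty is Theorem 2(i).

For (iii), the Berry–Esseen theorem, applied conditionally on the pilot, gives $\sqrt n(\bar Z-\mu_Z)\rightsquigarrow N(0,\sigma^2)$. On $\mathcal E$, Corollary 1 gives $0\le T-\mu_Z\lesssim(\eta_n\log^2n)^\rho=o(n^{-1/2})$. ∎
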